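\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bh}{\mathbf h}
\newcommand{\bu}{\mathbf u}
\newcommand{\bA}{\mathbf A}
\newcommand{\sT}{\mathsf T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
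\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}

\title{\textbf{Optimal Inapproximability of Wyner's Common\\ Information and the Common Entropy}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a joint distribution $p$ given as an $n\times n$ table, Wyner's common
information $J(p)$ and the common entropy $G(p)$ satisfy
$0\le J(p)\le G(p)\le\log n$. Bruno and Vaccaro showed that both are NP-hard to
approximate within an inverse-polynomial additive error. We determine the
optimal error. For every $\eps>0$ it is NP-hard, under deterministic
polynomial-time reductions, to distinguish $G(p)\le\eps\log n$ from
$J(p)\ge(1-\eps)\log n$, even for tables that are uniform on their support.
Consequently neither quantity can be approximated within
$(\frac12-\eps)\log n$, or within any constant factor, unless
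$\mathrm P=\mathrm{NP}$; the error $\frac12\log n$ is achieved without reading
the input. The same holds for the exact common information rate. The reduction
also shows that Maximum Edge Biclique and Maximum Balanced Biclique are NP-hard
to approximate within $n^{1-\eps}$. The proof combines an encoding of
assignments by matrix minors with a Fourier analysis of sums of local
polynomials.
\end{abstract}

\noindent\textbf{Index Terms.} Common information, common entropy, exact common
information, hardness of approximation, biclique, probabilistically checkable
proofs.

\section{Introduction}\label{sec:intro}

Suppose that the joint distribution $p$ of two random variables $X$ and $Y$,
with $n$ values each, is written out in full. Can one tell from the table, even
roughly, how much shared randomness is needed to produce the pair? Two standard
measures of this amount are Wyner's common information~\cite{Wyner} and the
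common entropy of Kumar, Li and El Gamal~\cite{KLE},
\[
 J(p)=\inf_{W:\,X\perp Y\mid W}I(X,Y;W),\qquad
 G(p)=\inf_{W:\,X\perp Y\mid W}H(W).
\]
A third is the exact common information rate
$\overline G(p)=\lim_t G(p^{\otimes t})/t$. By~\cite{KLE},
\begin{equation}\label{eq:chain}
 0\le J(p)\le\overline G(p)\le G(p)\le\log n .
\end{equation}
The number $\frac12\log n$ is therefore within $\frac12\log n$ of all three. We
show that, unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm improves
the constant $\frac12$.

\subsection{The computational status of common information}

Bruno and Vaccaro~\cite{BV} proved that $J$ and $G$ are NP-hard to compute.
They used two reductions, from Maximum Edge Biclique and from exact cover. These
exclude the additive errors $1/(16N^2)$ for $J$ and $1/(36L^2)$ for $G$, where
$N$ counts the positive entries of the table and $L$ all its entries. Their
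results leave room for an approximation scheme with any fixed additive error.
They also ask about the complexity of $\overline G$ and of the amortized
logarithmic nonnegative rank, which Braun, Jain, Lee and Pokutta~\cite{BJLP}
identify with $J$.

A large gap runs into a well-known obstacle. Lower bounds on $J$ come from the
absence of large bicliques in the support of $p$, and the approximability of
bicliques has been poorly understood. Hardness was derived from the assumption
that NP has no randomized subexponential algorithms~\cite{Khot,AMS}, and the
factor $n^{1-\eps}$ from strengthenings of the Unique Games
Conjecture~\cite{BGHKK,Man18}. In May 2026, Manurangsi~\cite{Man26} recorded that
not even the factor $1+\eps$ was known to be NP-hard for balanced bicliques.
Constant-factor NP-hardness has since been announced for two related problems,
Uniform Sparsest Cut~\cite{OpenAI} and Densest $k$-Subgraph (see~\cite{DkS}).
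There is also a second obstacle: a small value of $G$ calls for an exact
decomposition of the whole table, which one large biclique does not provide.

\subsection{Results of this paper}

Theorem~\ref{thm:main} gives a single reduction for all the quantities
in~\eqref{eq:chain}. A satisfiable formula is mapped to a table with
$G(p)\le\eps\log n$, and an unsatisfiable one to a table with
$J(p)\ge(1-\eps)\log n$. This yields the optimal additive inapproximability and
excludes every constant factor (Corollary~\ref{cor:approx}). It settles the
question of~\cite{BV} on the asymptotic quantities, and it gives the NP-hardness
of the factor $n^{1-\eps}$ for both biclique problems
(Corollary~\ref{cor:biclique}).

\subsection{Sources of the method}

Three ideas are taken from the sparsest cut preprint of OpenAI~\cite{OpenAI}:
a short, strongly mixing list of rank-one matrices obtained from algebraic
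curves; the encoding of Boolean tables by minors; and the exact correction of a
table along most directions. They are essential for keeping our reduction
polynomial. Sections~\ref{sec:degree} and~\ref{sec:test} adapt them, with full
proofs, so no statement of that preprint is assumed. These sections also use the
self-correction argument of Rubinfeld and Sudan~\cite{RS}, the Hadamard tests
of~\cite{ALMSS}, and a vanishing certificate in the style of~\cite{BS}.

The aim of making an unsatisfiable instance look random to every set of
positions goes back to Khot~\cite{Khot}. Our grid of queries follows the graph
test of Samorodnitsky and Trevisan~\cite{ST}. Summing many independent queries
follows Chan~\cite{Chan}, and dropping a few summands is the covering idea used
in~\cite{KMS}. We also draw on H{\aa}stad's amortization of free
bits~\cite{Has}, on the low-rank decoding of Khot and Saket~\cite{KS}, on
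Mossel's invariance argument~\cite{Mos}, on hashing protocols for
disjointness~\cite{HW}, and on Zuckerman's derandomization~\cite{Zuc}. The new
part is the graph of Section~\ref{sec:graph} and its analysis.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} states the results and Section~\ref{sec:outline}
outlines the proof. Sections~\ref{sec:degree} and~\ref{sec:test} build an
algebraic test for satisfiability. Section~\ref{sec:graph} turns it into a
bipartite graph and treats satisfiable formulas, and Section~\ref{sec:sound}
treats unsatisfiable ones. Section~\ref{sec:proof} completes the proof, and
Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and rectangles}

Logarithms are binary and $[n]=\{1,\dots,n\}$. Random choices are uniform unless
stated otherwise, and $\|\cdot\|$ is the $L_2$ norm for a probability measure.
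Two functions are \emph{$\delta$-close} if they differ on at most a fraction
$\delta$ of their domain. An auxiliary variable $W$ takes finitely many values,
and it is \emph{admissible} if $X\perp Y\mid W$.

A \emph{rectangle} is a product set $A\times B$, with \emph{sides} $A$ and $B$.
A \emph{labelled partition} of a set $E$ of pairs is a partition of $E$ into
rectangles, named by the words of a prefix-free binary code. The label of a pair
is the name of its rectangle.

\begin{lemma}\label{lem:rect}
Let $p$ be uniform on $E\subseteq[n]\times[n]$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If every rectangle in $E$ has at most $m$ cells, then
$J(p)\ge\log(|E|/m)$.
\item If $E$ has a labelled partition in which a random cell of $E$ has mean
label length $h$, then $G(p)\le h$, and some rectangle has at least $2^{-h}|E|$
cells.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is the argument of~\cite{BV}. Given a value of an admissible $W$, the
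pair $(X,Y)$ is supported on a rectangle in $E$. Hence $H(X,Y\mid W)\le\log m$.

(b) Let $W$ be the label of $(X,Y)$. Given $W$, the pair is uniform on a
rectangle, so $W$ is admissible. The code is prefix-free, so $H(W)\le h$, and
some value of $W$ has probability at least $2^{-H(W)}$.
\end{proof}

\subsection{Computational model and main results}

Tables are given explicitly, with rational entries in binary. All reductions are
deterministic.

\begin{theorem}[Optimal gap]\label{thm:main}
For every $\eps>0$ there is a polynomial-time algorithm that maps a $3$-CNF
formula to a set $E\subseteq[n]\times[n]$, with $n\ge2$ a power of two and
$|E|\ge(1-\eps)n^2$, such that the uniform table $p$ on $E$ has the following
properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If the formula is satisfiable, then $G(p)\le\eps\log n$, and $E$ contains
a rectangle with at least $n^{2-\eps}$ cells.
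\item If the formula is unsatisfiable, then $J(p)\ge(1-\eps)\log n$, and every
rectangle in $E$ has a side of size at most $n^\eps$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:approx}
For every $\eps>0$, each of $J$, $\overline G$ and $G$ is NP-hard to approximate
on $n\times n$ tables within the additive error $(\frac12-\eps)\log n$. Each is
also NP-hard to approximate within any constant factor.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\eps/2$. By~\eqref{eq:chain}, an estimate
with the stated error is below $\frac12\log n$ exactly when the formula is
satisfiable. For the second claim, the ratio $(1-\eps)/\eps$ is arbitrarily
large.
\end{proof}

\begin{corollary}\label{cor:biclique}
For every $\eps>0$, Maximum Edge Biclique and Maximum Balanced Biclique are
NP-hard to approximate within $n^{1-\eps}$ on bipartite graphs with $n$ vertices
on each side.
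\end{corollary}

\begin{proof}
In case (a) some biclique has at least $n^{2-\eps}$ edges, so both its sides
have size at least $n^{1-\eps}$. In case (b) every biclique has a side of size
at most $n^\eps$, and so at most $n^{1+\eps}$ edges. Now rescale $\eps$.
\end{proof}

\subsection{Results used without proof}

\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=*]
\item\label{F:curve} \emph{Curves}~\cite{GS,SAKSD}. Fix a power of two $w\ge16$.
For every $l\ge1$ there is a function field over $\F_{w^2}$ of genus at most
$w^l$, with a rational place $P_\infty$ and at least $w^{l+1}/2$ other rational
places. The values at these places of a basis of the Riemann--Roch space
$\mathcal L(2w^lP_\infty)$ can be computed in time polynomial in $w^l$.
\item\label{F:BLR} \emph{Linearity}~\cite{BCHKS}. A function
$f:\F_2^m\to\F_2$ that violates $f(y)+f(y')=f(y+y')$ with probability $\delta$
is $\delta$-close to a linear function.
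\item\label{F:cond} \emph{Somewhere condensers}~\cite{BKSSW}, \cite[Section~3]{Zuc}.
For every $\delta>0$ there is an integer $c$ such that, for all large $\nu$,
there are polynomial-time maps $C_1,\dots,C_c:\{0,1\}^\nu\to\{0,1\}^{\nu'}$,
with $\Omega(\nu)\le\nu'\le\nu$, for which $|A|\ge2^{\delta\nu}$ implies
$\max_i|C_i(A)|\ge2^{0.99\nu'}$.
\item\label{F:exp} \emph{Expanders}~\cite[Sections~3 and~8]{HLW}. For even
$\rho$ there is an explicit $8$-regular graph on $\{0,1\}^\rho$ whose nontrivial
normalized eigenvalues have absolute value at most $5\sqrt2/8$. In a regular
graph where the corresponding bound is $\beta$, a random walk lies in prescribed
sets of density at most $\beta$ at $t$ prescribed times with probability at most
$(2\beta)^{t-1}$.
\end{enumerate}

\section{Outline of the proof of Theorem~\ref{thm:main}}\label{sec:outline}

The core of the proof is a gap between two constants whose ratio is arbitrarily
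large.

\begin{proposition}\label{prop:graph}
For every integer $R\ge2$ there are an integer $K\ge16$ and a polynomial-time
algorithm that maps a $3$-CNF formula of length $N$ to a set
$\Gamma\subseteq\{0,1\}^\rho\times\{0,1\}^\rho$, with $\rho=\Theta(\log N)$
even, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Gamma$ has density $1-O(1/N)$;
\item if the formula is satisfiable, $\Gamma$ has a labelled partition in which
the label length of a random pair, counted as zero outside $\Gamma$, has mean at
most $20K/R$;
\item otherwise, every rectangle in $\Gamma$ has a side of density at most
$2^{-K/2}$.
\end{enumerate}
\end{proposition}

The argument has five steps.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item \emph{A test.} We build a ten-query test for satisfiability. The answers
of a correct proof have bounded degree along a family of subspaces that
generates an arbitrarily good expander (Lemma~\ref{lem:test}).
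\item \emph{Views.} A vertex of $\Gamma$ is a list of $K$ tuples of polynomials
in the bits of the proof. Two vertices are adjacent if their lists have no
nonconstant entry in common.
\item \emph{Short certificates.} Evaluation at a correct proof hashes a list to
values that have a description of length $O(K/R)$. This certifies almost all
adjacencies cheaply.
\item \emph{No large rectangles.} If there is no correct proof, a random list
falls inside any given set about as often as $K$ independent entries would
(Lemma~\ref{lem:main}). A violation would give a linear functional on
polynomials, from which we decode a proof.
\item \emph{Amplification.} A derandomized product of $\Theta(\log n)$ copies of
$\Gamma$ gives the table.
\end{enumerate}
Letters introduced inside a proof are local to that proof.

\section{Low degree along mixing subspaces}\label{sec:degree}

Let $\Omega$ be a finite vector space over $\F_2$. A finite family
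$(U_v)_{v\in\cD}$ of subspaces is \emph{$\lambda$-mixing} if every nonzero
linear functional vanishes on $U_v$ for at most a fraction $\lambda$ of the $v$.
For real $f$ put $\sT f(x)=\E f(x+u)$, with $v$ random and $u$ random in $U_v$.
The characters diagonalize $\sT$, and the nontrivial ones have eigenvalues in
$[0,\lambda]$. Hence
\begin{equation}\label{eq:mix}
 \bigl|\E[f\,\sT f']-\E f\,\E f'\bigr|\le\lambda\|f\|\|f'\|,\qquad
 \|\sT f\|^2\le(\E f)^2+\lambda^2\|f\|^2 .
\end{equation}
The same bounds hold for tensor products of such operators.

Now let $f$ take values in a vector space over $\F_2$. For
$\bh=(h_1,\dots,h_j)\in\Omega^j$ and $b\in\F_2^j$ write $b\bh=\sum_ib_ih_i$ and
$\Delta_\bh f(x)=\sum_bf(x+b\bh)$. We say that $f$ has \emph{degree less than
$j$ along $U$} if $\Delta_\bh f=0$ for all $\bh\in U^j$. Equivalently, $f$ is a
polynomial map of degree less than $j$ on every coset of $U$. The degree of a
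product is thus at most the sum of the degrees. The \emph{defect} $\df_j(f)$ is
the probability that $\Delta_\bh f(x)\ne0$, for random $v$, $\bh\in U_v^j$ and
$x$. Throughout, $k=2^j$.

\begin{lemma}\label{lem:diff}
Let $U$ be a subspace, and let functions $f_b$, $b\in\F_2^j$, violate
$\sum_bf_b(x+b\bh)=0$ with probability $\delta$ over $x\in\Omega$ and
$\bh\in U^j$. Then $\Pr_x[\Delta_\bu f_{b^*}(x)\ne0]\le k\delta$ for every
$b^*$ and every $\bu\in U^j$.
\end{lemma}

\begin{proof}
For $I\subseteq[j]$, the affine map
$b\mapsto x+b\bh+\sum_{i\in I:\,b_i=b_i^*}u_i$ has the same distribution as
$b\mapsto x+b\bh$. With probability at least $1-k\delta$ the equation holds for
all $k$ of these maps. Add the equations. If $b_i\ne b_i^*$, the terms with
$f_b$ cancel in pairs $I$, $I\triangle\{i\}$. What remains is
$\Delta_\bu f_{b^*}(x+b^*\bh)=0$.
\end{proof}

\begin{lemma}\label{lem:dich}
If $\lambda\le1/(4k)$, the density $\sigma$ of the support of $f$ satisfies
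$\sigma\le2\df_j(f)$ or $\sigma\ge1/(4k)$.
\end{lemma}

\begin{proof}
If $f(x)\ne0$ and $\Delta_\bh f(x)=0$, then $f(x+b\bh)\ne0$ for some $b\ne0$.
Each such $b\bh$ is uniform in $U_v$, so~\eqref{eq:mix} gives
$\sigma\le\df_j(f)+k(\sigma^2+\lambda\sigma)$. For $\sigma<1/(4k)$ the last term
is at most $\sigma/2$.
\end{proof}

\begin{lemma}\label{lem:correct}
Let $\delta,\lambda^2\le1/(36k^4)$. If $\Pr_x[\Delta_\bh f(x)\ne0]\le\delta$ for
all $v$ and all $\bh\in U_v^j$, then $f$ is $4\delta$-close to a function of
degree less than $j$ along every $U_v$.
\end{lemma}

\begin{proof}
A random $\bh$ means a random $v$ followed by a random $\bh\in U_v^j$. The
\emph{vote} of $\bh$ at $x$ is $\sum_{b\ne0}f(x+b\bh)$. Let $f_1(x)$ be a most
likely vote, and let $e(x)=\Pr_\bh[\Delta_\bh f(x)\ne0]$. Then $\E e\le\delta$,
and $f_1(x)=f(x)$ when $e(x)<\frac12$. So $f_1$ is $2\delta$-close to $f$.

If $\Delta_{\bh'}f(x+b\bh)=0$ and $\Delta_\bh f(x+b\bh')=0$ for all $b\ne0$,
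the votes of $\bh$ and $\bh'$ at $x$ both equal
$\sum_{b,b'\ne0}f(x+b\bh+b'\bh')$. Two independent votes therefore differ with
probability at most $2k\,\sT e(x)$. The same quantity bounds the probability that
one vote differs from $f_1(x)$.

Fix $v$ and $\bu\in U_v^j$, and let $e'$ be the indicator of
$\Delta_\bu f\ne0$. If $\bh$ votes for $f_1$ at all the points $x+b\bu$, then
$\Delta_\bu f_1(x)=\sum_{b\ne0}\Delta_\bu f(x+b\bh)$. A union bound over a
random $\bh$ shows that $\Delta_\bu f_1(x)\ne0$ implies
\[
 1\le2k\sum_b\sT e(x+b\bu)+k\,\sT e'(x).
\]
By~\eqref{eq:mix}, the right side has squared norm at most
$9k^4(\delta^2+\lambda^2\delta)\le\delta/2$. Thus $f_1$ satisfies the hypothesis
with $\delta/2$. Iterate. Since $\Omega$ is finite, the failure probabilities
eventually vanish, and the distances sum to at most $4\delta$.
\end{proof}

\section{An algebraic test for satisfiability}\label{sec:test}

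\subsection{Rank-one directions and minors}

\begin{lemma}[after \cite{OpenAI}]\label{lem:pencil}
For every $\lambda>0$ there are a field $\F$ of size $2^s$ and an algorithm
that, in time polynomial in $d$, produces a list $\cD$ of matrices of rank at
most one in $\F^{d\times d}$ with these properties. Its length is a power of two
and is $O(d)$. Its $\F$-span $\cM$ contains all diagonal matrices. The family
$(\F v)_{v\in\cD}$ is $\lambda$-mixing in $\cM$.
\end{lemma}

\begin{proof}
Use~\ref{F:curve} with $w\ge8/\lambda$, the least $l\ge1$ with $w^l\ge d$, and
exactly $w^{l+1}/2$ places $P$. By Riemann--Roch, $\mathcal L(2w^lP_\infty)$
contains $d$ independent functions $f_1,\dots,f_d$. A nonzero combination of
them has at most $2w^l$ zeros, so the vectors $u_P=(f_i(P))_i$ span $\F^d$.
After a change of basis they include the standard basis. List the matrices
$u_Pu_P^\top$.

A nonzero $\F_2$-linear functional on $\cM$ is the trace of a nonzero
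$\F$-linear functional $\ell$, and it vanishes on $\F v$ exactly when
$\ell(v)=0$. The map $P\mapsto\ell(u_Pu_P^\top)$ is given by a nonzero element
of $\mathcal L(4w^lP_\infty)$. It vanishes on at most a fraction $8/w$ of the
places.
\end{proof}

Note that $2^d\le|\cM|\le2^{O(d)}$. For $v\in\cD$, every minor of $A+tv$ is
affine in $t\in\F$, so minors have degree at most $1$ along $\F v$. We identify
$\bA=(A_1,A_2,A_3)\in\cM^3$ with a block-diagonal matrix. Its minors have degree
at most $3$ along $(\F v)^3$.

On diagonal matrices the principal minors, including the empty minor $1$, are
the multilinear monomials. Hence every function $\varphi$ on $\{0,1\}^d$ or
$\{0,1\}^{3d}$ determines a unique combination $\hat\varphi$ of principal minors
with $\hat\varphi(\diag a)=\varphi(a)$ for all Boolean $a$.

Given a formula of length $N$, choose $d=\Theta(\log N)$ with $2^d>2N$, and name
the literals by distinct nonzero strings in $\{0,1\}^d$. Let
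$\varphi_1(a_1,a_2,a_3)$ indicate that the triple is a clause. Let
$\varphi_2(a_1,a_2,a_3)$ indicate that $a_1,a_2$ are complementary literals and
$a_3=0$. Put
\[
 P(\bA;t_1,t_2,t_3)=\hat\varphi_1(\bA)\,t_1t_2t_3+\hat\varphi_2(\bA)(t_1+t_2+1).
\]
Let $Z(\bA)\in\F^{n_0}$ list the functions $\bA_{ii}^2+\bA_{ii}$ and a basis of
the span of the off-diagonal entries, viewed as linear functions on $\cM^3$.
Then $n_0=O(d)$, and $Z$ vanishes on Boolean diagonal matrices. For
$z:\cM\to\F$ and $q:\cM^3\to\F^{n_0}$ consider the equation
\begin{equation}\label{eq:identity}
 P\bigl(\bA;z(A_1),z(A_2),z(A_3)\bigr)=\langle Z(\bA),q(\bA)\rangle .
\end{equation}

\begin{lemma}\label{lem:identity}
If some $z,q$ satisfy~\eqref{eq:identity} on all of $\cM^3$, the formula is
satisfiable. Conversely, for a satisfiable formula there is such a pair in which
$z$ has degree at most $1$ along every $\F v$ and $q$ has degree at most $9$
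along every $(\F v)^3$.
\end{lemma}

\begin{proof}
Evaluate~\eqref{eq:identity} at Boolean diagonal matrices, and call a literal
$a$ true if $z(\diag a)=0$. The supports of $\varphi_1$ and $\varphi_2$ are
disjoint. So every clause has a true literal, and no two complementary literals
are both true.

Conversely, give the value $0$ to true literals and $1$ to all other strings,
and let $z$ be the extension of this function by principal minors. Write $D_S$
for the principal minor of $\bA$ on $S$. The left side of~\eqref{eq:identity} is
a combination of products $D_SD_T$, and it vanishes on Boolean diagonal
matrices.

Write $f\equiv f'$ if $f-f'$ is a combination of terms, each of which is an
entry of $Z$ times at most three minors. For $i\in S$, Laplace expansion shows
that $D_S-\bA_{ii}D_{S\setminus i}$ is a sum of off-diagonal entries times
minors. If $i\in S\setminus T$, this gives
$D_SD_T\equiv\bA_{ii}D_{S\setminus i}D_T\equiv D_{S\setminus i}D_{T\cup i}$. If
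$i\in S\cap T$, it gives
\[
 D_SD_T\equiv\bA_{ii}^2D_{S\setminus i}D_{T\setminus i}
 \equiv\bA_{ii}D_{S\setminus i}D_{T\setminus i}\equiv D_{S\setminus i}D_T .
\]
By induction $D_SD_T\equiv D_{S\cup T}$. The left side of~\eqref{eq:identity} is
thus equivalent to a combination of principal minors. That combination vanishes
on Boolean diagonal matrices, so it is zero. Collecting the coefficients of the
entries of $Z$ gives $q$.
\end{proof}

\subsection{The Boolean test}

Identify $\F$ with $\F_2^s$ additively; inner products are now over $\F_2$. Let
$\cY=(\F_2^{s+1})^{\otimes3}\oplus\F_2^{sn_0}$. Since $P$ is affine in each
$t_i$, there is a linear map $\Phi_\bA:\cY\to\F_2^s$ whose value at
$\bigl(\bigotimes_i(1,t_i),q\bigr)$ is the difference of the two sides
of~\eqref{eq:identity}, with $t_i$ in place of $z(A_i)$ and $q$ in place of
$q(\bA)$.

A \emph{proof} $\pi$ consists of two tables of bits, $\pi_1$ on
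$\cM\times\F_2^s$ and $\pi_2$ on $\cM^3\times\cY$. The test chooses
$\bA\in\cM^3$, vectors $\zeta_1,\zeta_2,\zeta_3,\gamma\in\F_2^s$, bits
$e_1,e_2,e_3$, and $y,y'\in\cY$. It checks that
\begin{align}
 \pi_1(A_1,\zeta_1)+\pi_1(A_1,\zeta_2)&=\pi_1(A_1,\zeta_1+\zeta_2),\tag{T1}\\
 \pi_2(\bA,y)+\pi_2(\bA,y')&=\pi_2(\bA,y+y'),\tag{T2}\\
 \pi_2(\bA,y)+\pi_2\bigl(\bA,y+\textstyle\bigotimes_i(e_i,\zeta_i)\bigr)
   &=\textstyle\prod_i\bigl(e_i+\pi_1(A_i,\zeta_i)\bigr),\tag{T3}\\
 \pi_2(\bA,y)&=\pi_2(\bA,y+\Phi_\bA^\top\gamma).\tag{T4}
\end{align}
There are ten queries, each uniform in its table. The four conditions say that
four \emph{test polynomials}, of degree at most $3$ in the ten answers, vanish.

The random choices form a vector space $\Omega_1=\cM^3\times\cH$ of dimension
$O(d)$. The subspaces $U_v=(\F v)^3\times\cH$ are $\lambda$-mixing in it. For a
given proof, each of the ten answers is a function on $\Omega_1$, which we call
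an \emph{answer function}.

\begin{lemma}\label{lem:test}
\begin{enumerate}[label=\textup{(\alph*)}]
\item A satisfiable formula has a proof that always passes and whose answer
functions have degree at most $12$ along every $U_v$.
\item For every $j$ there is $\eps_0>0$ such that the following holds whenever
$\lambda\le\eps_0$. If the formula is unsatisfiable and all answer functions of
a proof have $\df_j\le\eps_0$, then the proof fails with probability greater
than $\eps_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $z,q$ from Lemma~\ref{lem:identity} and put
$w(\bA)=\bigl(\bigotimes_i(1,z(A_i)),q(\bA)\bigr)$. Set
$\pi_1(A,\zeta)=\langle\zeta,z(A)\rangle$ and
$\pi_2(\bA,y)=\langle y,w(\bA)\rangle$. All checks pass. The function $w$ has
degree at most $9$, so the first nine answers have degree at most $12$. The
second answer in (T4) equals the first.

(b) Implied constants depend only on $j$, and not on $\F$ or $d$. Suppose that
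the proof fails with probability at most $\eps_0$. By (T1), (T2)
and~\ref{F:BLR}, the tables are $\eps_0$-close to $\langle\zeta,z(A)\rangle$ and
$\langle y,w(\bA)\rangle$ for some functions $z$ and $w$. Replace them by these
tables. The failure probability and the defects remain $O(\eps_0)$.

If the first part of $w(\bA)$ is not $\bigotimes_i(1,z(A_i))$, then (T3) fails
at $\bA$ with probability at least $1/8$. If $\Phi_\bA w(\bA)\ne0$, then (T4)
fails with probability $1/2$. So, with $q$ the second part of $w$,
equation~\eqref{eq:identity} holds outside a set of density $O(\eps_0)$.

By Markov's inequality, for at least half of the $v$ both
$\langle\zeta_1,z(A_1)\rangle$ and $\langle y,w(\bA)\rangle$ have defect
$O(\eps_0)$ along $U_v$. These $v$ form a $2\lambda$-mixing family. For each of
them apply Lemma~\ref{lem:diff}, with all $f_b$ equal, to directions $\bu$ whose
$\cH$-components are zero. A nonzero vector has inner product $1$ with half of
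all vectors, so $z$ and $q$ satisfy the hypothesis of Lemma~\ref{lem:correct}
with $\delta=O(\eps_0)$.

Replace $z$ and $q$ by their corrections. The difference of the two sides
of~\eqref{eq:identity} now has degree at most $3j$ along this family, and its
support has density $O(\eps_0)$. For small $\eps_0$, Lemma~\ref{lem:dich} with
$3j+1$ in place of $j$ shows that it is zero. By Lemma~\ref{lem:identity} the
formula is satisfiable.
\end{proof}

\section{The reduction graph}\label{sec:graph}

\subsection{The construction}

Fix $R\ge2$. The other parameters are listed in Table~\ref{tab:par} in the order
in which they are chosen. None depends on the formula. It is important that
$\lambda$, and with it $\F$, is chosen last.

\begin{table}[htbp]
\centering
\begin{tabular}{@{}lll@{}}
\toprule
Symbol & Value & Role\\
\midrule
$r$ & $R+2$ & degree of the local polynomials\\
$j,\ k,\ K$ & $j$ large, $k=2^j$, $K=k^2$ & size of a view\\
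$\theta$ & $2^{-2K}$ & threshold for Fourier coefficients\\
$m_1,\ m_2$ & $\lceil9K/R\rceil$, $k^2\theta^{-6}$ & frozen coordinates, probes\\
$L$ & Lemma~\ref{lem:functional} & tests in a block\\
$\eps_1,\ \eps_2,\ m_3$ & Lemmas~\ref{lem:functional} and~\ref{lem:main} & error bounds, checking coordinates\\
$M$ & large & blocks in a pool\\
$\lambda$ & small & mixing\\
\bottomrule
\end{tabular}
\caption{Parameters of the construction.}\label{tab:par}
\end{table}

\emph{Blocks.} A \emph{block} is an element $x$ of $\Omega=\Omega_1^L$, that is,
a list of $L$ runs of the test. The subspaces $V_v=U_v\times\dots\times U_v$ are
$\lambda$-mixing in $\Omega$. Let $\cR$ be the space of polynomial functions of
degree at most $r$ on $\F_2^{10L}$. For $\Lambda\in\cR$, let $\Lambda[x]$ be the
multilinear polynomial in the bits of the proof obtained by substituting the
$10L$ bits queried by $x$.

For a block $x$ and an affine function $\ell$ on $\F_2^{10L}$, let
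$\cN(x,\ell)\subseteq\cR$ be the span of the following products:
\begin{itemize}[itemsep=0pt,topsep=3pt]
\item $\ell\Lambda$, where $\deg\Lambda\le r-1$;
\item $\tau\Lambda$, where $\tau$ is a test polynomial of one of the runs of $x$
and $\deg\Lambda\le r-3$.
\end{itemize}

\emph{Positions.} The set of \emph{colours} is
$\cC=\F_2^{m_1}\times\F_2^{m_1}\times[8j]$. Put $\cV=\cR^\cC$, and extend the
notation $\Lambda[x]$ colour by colour. A \emph{pool} is a tuple
$x\in\Omega^M$. A pool and a vector $\Lambda\in\cV^M$ determine the
\emph{position}
\[
 \sum_{i=1}^M\Lambda_i[x_i].
\]
A position is only this tuple of polynomials, one for each colour; it does not
record $x$ or $\Lambda$. Let $\mu$ be the distribution of the position for
random $x$ and $\Lambda$. A position is \emph{constant} if all its polynomials
are constant. Given the pool, the coefficients of a fixed queried bit in the
different colours are independent and uniform. So the constant positions have
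measure at most $2^{-|\cC|}\le1/3$.

\emph{Views.} A \emph{left view} is a list of $K$ positions, indexed by
$t=(a,b)\in\F_2^j\times\F_2^j$. The position with index $t$ is given by a pool
$x_t$ and a vector $\Lambda_t$, which are sampled independently in each
coordinate $i\in[M]$.
\begin{itemize}[itemsep=2pt,topsep=3pt]
\item The first $m_1$ coordinates are \emph{frozen}. Choose one block $x_i$ and
put $x_{t,i}=x_i$ for all $t$. Choose an affine function $\ell_i$, and let
$\cN_i\subseteq\cV$ be the product over the colours $(c,c',e)$ of the spaces
$\cN(x_i,\ell_i+c_i)$.
\item The other coordinates are \emph{moving}. Choose $v\in\cD$, a block $x$
and $\bh\in V_v^{2j}$, and put $x_{t,i}=x+t\bh$. Put $\cN_i=\{0\}$.
\end{itemize}
In both cases choose independent elements $\alpha_{a,i},\beta_{b,i}\in\cV$ and
$\kappa_{t,i}\in\cN_i$, and put
\[
 \Lambda_{t,i}=\alpha_{a,i}+\beta_{b,i}+\kappa_{t,i}.
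\]
A \emph{right view} is defined in the same way with $\ell_i+c'_i$ in place of
$\ell_i+c_i$. Every position of a view has distribution $\mu$. In a moving
coordinate, two distinct indices $t,t'$ receive blocks related by one step of
the operator $\sT$ of the family $(V_v)$.

\emph{The graph.} A view can be sampled from a uniform \emph{seed} in
$\{0,1\}^\rho$, with $\rho=\Theta(d)$ even. Indeed, $|\cD|$ is a power of two,
and all other choices are uniform in binary vector spaces of dimension $O(d)$.
A pair of seeds belongs to $\Gamma$ if the left view of the first and the right
view of the second share no nonconstant position. The set $\Gamma$ is computable
in time $2^{O(d)}$.

\subsection{Density, and satisfiable formulas}

\begin{proof}[Proof of Proposition~\ref{prop:graph}\textup{(a)}]
A nonconstant position involves some bit of the proof, and a random pool queries
that bit with probability at most $10LM/2^d$. Two independent views therefore
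share a nonconstant position with probability at most
$10K^2LM/2^d=O(1/N)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:graph}\textup{(b)}]
Let $\pi$ be the proof of Lemma~\ref{lem:test}(a). We describe a protocol
between the holders of the two seeds. It stops exactly on the pairs in $\Gamma$,
and its transcripts are the labels.

The left player announces $c\in\F_2^{m_1}$, where $c_i$ is the value of $\ell_i$
on the answers of $\pi$ in the $i$-th frozen block. The right player announces
$c'$ in the same way. The \emph{hash} of a position is the vector in $\F_2^{8j}$
obtained by evaluating at $\pi$ its polynomials of the colours $(c,c',e)$,
$e\in[8j]$.

In these colours every $\kappa_{t,i}$ of either view evaluates to zero. Each
hash bit of a view, as a function of $(a,b)$, therefore has the form
$P_a(b)+P'_b(a)$. Here $P_a$ comes from the terms $\alpha_{a,i}$ and $P'_b$ from
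the terms $\beta_{b,i}$, and these $2k$ polynomials on $\F_2^j$ have degree at
most $12r$. Each player announces these polynomials, and with them all $K$
hashes. So far they have used at most
\[
 2m_1+32jk(j+1)^{12r}
\]
bits. If the two sets of hashes are disjoint, the protocol stops.

The constant coefficients of the $\beta_{b,i}$ make each left hash uniform,
given $c$, $c'$ and the right view. So the sets meet with probability at most
$K^22^{-8j}=K^{-2}$. In that case the players continue in rounds. In each round
they apply a new public random function from positions to $[2K^2]$, announce the
images of their nonconstant positions with $O(K\log K)$ bits, and stop if the
images are disjoint. For a pair in $\Gamma$, each round succeeds with
probability at least $1/2$. Fix the public functions so that all pairs in
$\Gamma$ stop and the mean length is at most its expectation.

Complete transcripts are prefix-free, and the pairs with a given complete
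transcript form a rectangle in $\Gamma$. For fixed $R$ the mean length is at
most $18K/R+o(K)$ as $j\to\infty$. We choose $j\ge2$ so that it is at most
$20K/R$.
\end{proof}

\section{Unsatisfiable formulas}\label{sec:sound}

Throughout this section the formula is unsatisfiable. We consider left views;
the argument for right views is identical.

\subsection{Linear functionals on polynomials}

A \emph{functional} is an $\F_2$-linear map $g$ from the multilinear polynomials
of degree at most $r$ in the bits of the proof to $\F_2$. For a block $x$ define
$g_x(\Lambda)=g(\Lambda[x])$ on $\cR$. We call $g$ \emph{negligible} if
$\Pr_x[g_x\ne0]\le\eps_1$. We call it \emph{fragile} if $g_x$ vanishes on
$\cN(x,\ell)$ with probability at most $2^{-R}$ over $x$ and $\ell$. For
functionals $g^b$, $b\in\F_2^j$, the \emph{row equation} is
\begin{equation}\label{eq:row}
 \sum_b g^b_{x+b\bh}=0\quad\text{on }\cR,
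\end{equation}
where $v$, $x\in\Omega$ and $\bh\in V_v^j$ are random.

\begin{lemma}\label{lem:functional}
There is $L$, depending only on $R$ and $j$, such that for every $\eps_1>0$
there is $\eps_2>0$ with the following property for all
$\lambda\le\min\{\eps_0,1/(4k)\}$. If~\eqref{eq:row} fails with probability at
most $\eps_2$, then every $g^b$ is negligible or fragile.
\end{lemma}

\begin{proof}
Fix $g=g^b$ and put $f_\Lambda(x)=g_x(\Lambda)$. Let $\delta_v$ be the
probability that~\eqref{eq:row} fails given $v$. By Lemma~\ref{lem:diff},
\begin{equation}\label{eq:defects}
 \Pr_x[\Delta_\bu f_\Lambda(x)\ne0]\le k\delta_v
 \quad(\Lambda\in\cR,\ \bu\in V_v^j),\qquad \E_v\delta_v\le\eps_2 .
\end{equation}

\emph{Step 1: $g$ is negligible or rarely zero.} By Lemma~\ref{lem:dich}, the
support of each $f_\Lambda$ has density at most $2k\eps_2$ or at least $1/(4k)$.
If the first case holds for all monomials, then $g$ is negligible, provided
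$2k\eps_2\dim\cR\le\eps_1$. Otherwise the second case holds for some monomial,
which involves at most $r$ runs. Its copies on $\lfloor L/r\rfloor$ disjoint
groups of runs give independent values with the same distribution. So for large
$L$,
\[
 \Pr[g_x=0]\le(1-1/(4k))^{\lfloor L/r\rfloor}\le2^{-R-2}.
\]
We show that $g$ is then fragile.

\emph{Step 2: low rank gives a point.} Let $N_x$ be the space of affine
functions $\ell$ with $g_x(\ell\Lambda)=0$ whenever $\deg\Lambda\le r-1$. Call
$x$ \emph{dangerous} if $g_x\ne0$, the codimension of $N_x$ is at most $R$, and
$g_x$ vanishes on all the products $\tau\Lambda$ in the definition of
$\cN(x,\ell)$. Let $x$ be dangerous.

Suppose that $1\in N_x$. Then $g_x$ vanishes in degrees below $r$. Complete a
basis of the linear forms in $N_x$ to a coordinate system by at most $R$
variables. Since $r>R$, every monomial of degree $r$ in these coordinates has a
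factor in $N_x$. So $g_x=0$, a contradiction.

Hence $1\notin N_x$, and a basis of $N_x$ is completed to an affine coordinate
system by at most $R-1$ of the original variables. These variables parametrize
the common zero set $A$ of $N_x$. For $o\in A$ let $\chi_o$ be the product of
literals in these variables that indicates $o$ within $A$. Since $g_x$ vanishes
on all monomials with a factor in $N_x$,
\[
 g_x(\Lambda)=\sum_{o\in A}g_x(\chi_o)\Lambda(o)\qquad(\Lambda\in\cR).
\]
Choose $o$ with $g_x(\chi_o)=1$ and write $\chi=\chi_o$. Then
$\deg\chi\le r-3$, and $g_x(\chi\Lambda)=\Lambda(o)$ whenever $\deg\Lambda\le3$.
In particular $o$ is a zero of every test polynomial of $x$. Define a proof
$\pi^\chi$ by giving each bit $u$ the value $g(\chi[x]\,u)$. Its answers on the
block $x$ are the coordinates of $o$. So $\pi^\chi$ passes all $L$ runs of $x$.

\emph{Step 3: dangerous blocks are rare.} Fix one of the at most $(20L+1)^R$
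products $\chi$ of fewer than $R$ literals. The proof $\pi^\chi$ depends only on
the runs that $\chi$ involves. Its answer functions are restrictions of
functions $f_{\chi\Lambda}$, where $\Lambda$ is a variable of one further run.
Apply~\eqref{eq:defects} to random directions supported on that run. It shows
that each answer function has expected defect at most $k\eps_2$.

Except with probability $10k\eps_2/\eps_0$, all ten defects are therefore at
most $\eps_0$. In that case Lemma~\ref{lem:test}(b) applies, and $\pi^\chi$
passes the remaining runs with probability at most $(1-\eps_0)^{L-R}$. Thus
\[
 \Pr[x\text{ is dangerous}]
 \le(20L+1)^R\bigl((1-\eps_0)^{L-R}+10k\eps_2/\eps_0\bigr).
\]
This is at most $2^{-R-2}$ if $L$ is large and then $\eps_2$ is small.

If $g_x\ne0$ and $x$ is not dangerous, then $g_x$ vanishes on $\cN(x,\ell)$ for
at most a fraction $2^{-R-1}$ of the $\ell$. The three bounds add up to
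$2^{-R}$.
\end{proof}

\subsection{Fourier coefficients of a set of positions}

Fix a set $S$ of positions. For a pool $x$, let $F_x(\Lambda)\in\{0,1\}$
indicate that $\sum_i\Lambda_i[x_i]\in S$. For a \emph{frequency}
$\xi\in(\cV^*)^M$ put
$\widehat F_x(\xi)=\E_\Lambda F_x(\Lambda)(-1)^{\xi(\Lambda)}$. Call $\xi$
\emph{heavy} for $x$ if $|\widehat F_x(\xi)|\ge\theta$. By Parseval's identity
there are at most $\theta^{-2}$ heavy frequencies.

Permuting the coordinates of a pool permutes the coordinates of its frequencies.
We use the same notation for shorter pools. Deleting a block amounts to setting
its $\Lambda_i$ to zero, and so
\begin{equation}\label{eq:restrict}
 \widehat F_{x'}(\xi')=\sum_\eta\widehat F_{(y,x')}(\eta,\xi').
\end{equation}

The first $m=m_1+m_2+m_3$ coordinates are the \emph{test coordinates}. They
consist of the frozen coordinates, then $m_2$ \emph{probes}, then $m_3$
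\emph{checking coordinates}. The others are \emph{base coordinates}. A
\emph{coloured functional} $g$ is a tuple of functionals indexed by $\cC$. For
each block $x$ it defines $g_x\in\cV^*$, by summing over the colours.

\begin{lemma}\label{lem:heavy}
To every $x'\in\Omega^{M-m}$ one can assign a set $\cG(x')$ of at most
$3\theta^{-2}$ coloured functionals with the following property. For a random
pool $x$ with base part $x'$, except with probability
$9\theta^{-4}|\cV|^m m/M$, every heavy $\xi$ has some $g\in\cG(x')$ with
$\xi_i=g_{x_i}$ for all $i\le m$.
\end{lemma}

\begin{proof}
For each $\xi'$ with $|\widehat F_{x'}(\xi')|\ge2\theta/3$ we define one
coloured functional $g$; there are at most $3\theta^{-2}$ such $\xi'$. Let $u$
be a monomial in the bits of the proof, placed in one colour. Consider the
indicator of $eu+\sum_i\Lambda'_i[x'_i]\in S$ as a function of $e\in\F_2$ and
$\Lambda'$. Let $g(u)$ be the bit $e^*$ for which its Fourier coefficient at
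$(e^*,\xi')$ is larger in absolute value, with ties broken arbitrarily. Extend
$g$ linearly.

For a heavy $\xi$ let $D(\xi)=\sum_\eta|\widehat F_x(\xi+\eta)|$, where $\eta$
ranges over the nonzero frequencies supported on the test coordinates. By
symmetry we may fix the pool and choose the $m$ test coordinates at random. A
given $\eta\ne0$ is supported on them with probability at most $m/M$. By
Cauchy--Schwarz and Parseval, $\E D(\xi)^2\le|\cV|^m m/M$. So, outside an event
of the stated probability, $D(\xi)<\theta/3$ for all heavy $\xi$.

Take such a $\xi$, with base part $\xi'$. By~\eqref{eq:restrict},
$|\widehat F_{x'}(\xi')|\ge2\theta/3$, so $\xi'$ defines a functional $g$. Let
$i\le m$, let $\Lambda\in\cV$ be a monomial in one colour, and put
$u=\Lambda[x_i]$. The coefficient at $(e^*,\xi')$ used to define $g(u)$ is the
sum of $\widehat F_x(\eta,\xi')$ over all $\eta$ with $\eta_i(\Lambda)=e^*$. Its
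absolute value exceeds $2\theta/3$ if $e^*=\xi_i(\Lambda)$, and is below
$\theta/3$ otherwise. Hence $g(u)=\xi_i(\Lambda)$.
\end{proof}

The zero frequency needs a separate argument. Put
$\overline F(x)=\widehat F_x(0)\in[0,1]$, so that $\E\overline F=\mu(S)$.

\begin{lemma}\label{lem:zero}
If $M$ is large enough and then $\lambda$ is small enough, the pools of a random
view satisfy $\E\prod_t\overline F(x_t)\le\mu(S)^K+2^{-K-1}$ for every $S$.
\end{lemma}

\begin{proof}
Let $x_{-i}$ be the pool $x$ without its $i$-th block. By~\eqref{eq:restrict},
$\overline F(x_{-i})-\overline F(x)$ is the sum of the coefficients whose
frequency has support $\{i\}$. By Cauchy--Schwarz and Parseval, the squares of
these differences sum over $i$ to at most $|\cV|$. Let $\E_i$ denote the average
over the $i$-th block. By symmetry,
\[
 \|\overline F-\E_i\overline F\|^2\le\iota:=|\cV|/M .
\]

Go through the coordinates in order, and replace the blocks $(x_{t,i})_t$ by $K$
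independent blocks. At the end the expectation is $\mu(S)^K$. At step $i$ write
$\overline F(x_t)=A_t+B_t$ with $A_t=\E_i\overline F(x_t)$, and expand the
product into $2^K$ terms. The term without a factor $B_t$ is unchanged, and the
terms with one such factor have mean zero. We bound the mean of each other term,
both before and after the step.

For a frozen coordinate the bound is $\iota$, by Cauchy--Schwarz. For a moving
coordinate, a term with exactly two factors $B_t$ has mean at most $\lambda$ in
absolute value, by~\eqref{eq:mix} applied conditionally on the other
coordinates. At this stage the frozen coordinates have been replaced, so
\eqref{eq:mix} also applies to any two whole pools and gives
$\E B_t^2B_{t'}^2\le\iota^2+\lambda$. A term with three or more factors is
therefore bounded by
$\|B_tB_{t'}\|\,\|B_{t''}\|\le\sqrt{\iota^3+\lambda\iota}$. The total change is
at most
\[
 2^{K+1}\Bigl(m_1\iota+M\lambda+M\sqrt{\iota^3+\lambda\iota}\Bigr).
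\]
As $\lambda\to0$ this tends to a quantity of order $M^{-1/2}$.
\end{proof}

\subsection{Views inside a set}

\begin{lemma}\label{lem:main}
The parameters can be chosen so that, for every set $S$, all positions of a
random view lie in $S$ with probability at most $\mu(S)^K+2^{-K}$.
\end{lemma}

\begin{proof}
Condition on the pools and on the functions $\ell_i$. For $a\in\F_2^j$ put
\[
 \Psi_a(\beta)=\E_{\alpha,\kappa}\prod_b
 F_{x_{ab}}(\alpha_a+\beta_b+\kappa_{ab})\in[0,1].
\]
The conditional probability in question is $\E_\beta\prod_a\Psi_a(\beta)$. Say
that a tuple of frequencies $(\xi^b)_b$ \emph{survives} if $\sum_b\xi^b=0$ and
every $\xi^b_i$ vanishes on $\cN_i$. Averaging over $\alpha$ and $\kappa$
removes all other tuples from the Fourier expansion of $\Psi_a$. Hence
\[
 \E_\beta\Psi_a=\prod_b\overline F(x_{ab}),\qquad
 \Var_\beta\Psi_a=\sum_{\substack{(\xi^b)\ne0\\ \text{surviving}}}\
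 \prod_b\widehat F_{x_{ab}}(\xi^b)^2 .
\]
In a surviving tuple each $\xi^b$ is determined by the others. The tuples in
which some $\xi^b$ is not heavy therefore contribute at most $k\theta^2$ to the
variance. We claim that, for each $a$,
\begin{equation}\label{eq:claim}
 \Pr[\text{some nonzero tuple of heavy frequencies survives}]\le6\theta^2 .
\end{equation}
Given this, $\E\Var_\beta\Psi_a\le(k+6)\theta^2$. Replacing every $\Psi_a$ by
its mean then changes the expected product by at most
$k\sqrt{k+6}\,\theta\le2^{-K-1}$, and Lemma~\ref{lem:zero} finishes the proof.

It remains to prove~\eqref{eq:claim}. Let $\cG_b$ be the set assigned by
Lemma~\ref{lem:heavy} to the base part of $x_{ab}$. The test coordinates are
independent of all these sets. We exclude four events, each of probability at
most $\theta^2$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The conclusion of Lemma~\ref{lem:heavy} fails for some $x_{ab}$. This is
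unlikely enough for large $M$.
\item Some tuple in $\prod_b\cG_b$ violates~\eqref{eq:row} in some colour with
probability greater than $\eps_2$, and yet satisfies the row equation on all
checking coordinates. This has probability at most
$(3\theta^{-2})^k(1-\eps_2)^{m_3}$, which fixes $m_3$.
\item Some $g\in\bigcup_b\cG_b$ has a fragile component, and $g_{x_i}$ vanishes
on $\cN_i$ for all frozen $i$. In that component's colour, the functions
$\ell_i+c_i$ are independent and uniform. So the probability is at most
$3k\theta^{-2}2^{-Rm_1}\le3k\,2^{-5K}\le\theta^2$.
\item For some $b$, some $g\in\cG_b$ has only negligible components, and
$g_{x_{ab,i}}\ne0$ for a frozen coordinate or a probe $i$. This has probability
at most $3k\theta^{-2}|\cC|(m_1+m_2)\eps_1$, which fixes $\eps_1$.
\end{enumerate}

Suppose that none of these events occurs and that a nonzero heavy tuple
$(\xi^b)$ survives. By (i), on the test coordinates it is given by a tuple in
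$\prod_b\cG_b$. By (ii) and Lemma~\ref{lem:functional}, all components of that
tuple are negligible or fragile. By (iii) they are negligible. By (iv), every
$\xi^b$ vanishes on the frozen coordinates and on the probes.

Choose $b$ with $\xi^b\ne0$, and let $i$ be its first nonzero coordinate. This
is a moving coordinate and is not a probe. Since the frequencies sum to zero,
$\xi^{b'}_i\ne0$ for some $b'\ne b$. So the following two events both occur:
\begin{itemize}[itemsep=0pt,topsep=3pt]
\item $\mathcal E_i$: some heavy frequency of $x_{ab}$ has $i$ as its first
nonzero coordinate;
\item $\mathcal E'_i$: some heavy frequency of $x_{ab'}$ is nonzero at $i$ and
zero on all probes.
\end{itemize}
Condition on the frozen blocks. Then $\sum_i\Pr[\mathcal E_i]\le\theta^{-2}$.
The coordinate $i$ and the $m_2$ probes are exchangeable in $x_{ab'}$, and a
frequency has at most one of them as its only nonzero coordinate among them.
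Hence $\Pr[\mathcal E'_i]\le\theta^{-2}/m_2$. By~\eqref{eq:mix}, applied to the
moving parts of the two pools,
$\Pr[\mathcal E_i\cap\mathcal E'_i]\le\Pr[\mathcal E_i]\Pr[\mathcal E'_i]+\lambda$.
Summing over $b$, $b'$ and $i$ gives at most
$k^2(\theta^{-4}/m_2+M\lambda)\le2\theta^2$ for small $\lambda$. This
proves~\eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:graph}\textup{(c)}]
Let $A\times B\subseteq\Gamma$. Let $S$ and $S'$ be the sets of positions that
occur in the left views of $A$ and in the right views of $B$. They share only
constant positions, so $\mu(S)+\mu(S')\le4/3$, and one of them has measure at
most $2/3$. By Lemma~\ref{lem:main} the corresponding side has density at most
$(2/3)^K+2^{-K}$. This is at most $2^{-K/2}$, because $K\ge16$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We may assume that $\eps\le1/2$ and, by padding, that the formula is long. Take
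$c$ from~\ref{F:cond} with $\delta=\eps/2$. Apply Proposition~\ref{prop:graph}
with $R\ge32c^2/\eps$, and put $\beta=2^{-K/2}$. Let $\nu$ be a constant
multiple of $\rho$, large enough that $\nu'\ge10\rho$, and put $n=2^\nu$. Then
$n$ is polynomial in $N$.

\emph{The table.} Cut each fibre of $C_i$ into pieces of size $2^{\nu-\nu'}$ and
at most one smaller piece. There are at most $2^{\nu'+1}$ pieces, and numbering
them defines $C'_i:\{0,1\}^\nu\to\{0,1\}^{\nu'+1}$. We have
$|C'_i(A)|\ge|C_i(A)|$ for every $A$. For a random $x$, the distribution of
$C'_i(x)$ is pointwise at most twice the uniform one.

The $3K$-th power of the graph in~\ref{F:exp} has degree $2^{9K}$ and eigenvalue
bound at most $\beta$. Put $T=\lfloor\nu'/(10K)\rfloor$. Since
$\rho+9KT\le\nu'$, a prefix of $C'_i(x)$ describes a walk
$\sigma_{i,1}(x),\dots,\sigma_{i,T}(x)$ in this graph. For
$x,y\in\{0,1\}^\nu$ define
\[
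 (x,y)\in E\iff
 \bigl(\sigma_{i,\tau}(x),\sigma_{i',\tau}(y)\bigr)\in\Gamma
 \quad\text{for all }i,i'\in[c]\text{ and }\tau\in[T].
\]
This takes polynomial time. For random $x$ and $y$, each of these $c^2T$ pairs
of seeds has a distribution at most four times the uniform one. By
Proposition~\ref{prop:graph}(a), $E$ has density $1-O(T/N)\ge1-\eps$.

\emph{Satisfiable formulas.} Label a cell of $E$ by the concatenation of the
labels of its $c^2T$ pairs of seeds. This is a labelled partition of $E$. Since
$|E|\ge n^2/2$, its mean label length is at most
\[
 2\cdot c^2T\cdot4\cdot\frac{20K}{R}\le\frac{16c^2\nu}{R}\le\frac\eps2\log n .
\]
By Lemma~\ref{lem:rect}(b), $G(p)\le\eps\log n$, and some rectangle has at least
$n^{2-\eps/2}/2\ge n^{2-\eps}$ cells.

\emph{Unsatisfiable formulas.} Suppose that $A\times B\subseteq E$ with
$|A|,|B|\ge n^{\eps/2}$. By~\ref{F:cond}, $|C'_i(A)|\ge2^{0.99\nu'}$ for some
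$i$. If $\sigma_{i,\tau}(A)$ had density at most $\beta$ for at least half of
the $\tau$, then~\ref{F:exp} and $2\beta\le2^{-K/3}$ would give
\[
 |C'_i(A)|\le2^{\nu'+1}(2\beta)^{T/2-1}\le2^{\nu'-\nu'/60+O(K)}<2^{0.99\nu'} .
\]
So $\sigma_{i,\tau}(A)$ has density greater than $\beta$ for more than half of
the $\tau$. The same holds for $\sigma_{i',\tau}(B)$, for some $i'$. For a
common $\tau$, the rectangle
$\sigma_{i,\tau}(A)\times\sigma_{i',\tau}(B)\subseteq\Gamma$ contradicts
Proposition~\ref{prop:graph}(c).

Every rectangle in $E$ thus has a side smaller than $n^{\eps/2}$, and at most
$n^{1+\eps/2}$ cells. By Lemma~\ref{lem:rect}(a),
$J(p)\ge(1-\eps/2)\log n-1\ge(1-\eps)\log n$. \qed

\section{Comparison with earlier results and open problems}\label{sec:open}

At the scale of the gaps in~\cite{BV}, the quantities $J$ and $G$ behave
differently and were treated by different reductions. At the scale $\log n$,
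Theorem~\ref{thm:main} separates an upper bound on the larger from a lower bound
on the smaller, so one construction serves for every quantity between them. Our
tables are nearly full, and $I(X;Y)\le\log(n^2/|E|)$ is close to zero in both
cases. The price is an exponent in the running time that grows very fast as
$\eps\to0$. The reductions of~\cite{BV} are far smaller, and their hardness
results for sparse tables are not implied by ours.

Three questions remain.
\begin{enumerate}
\item \emph{Growing factors.} We exclude every constant factor. Which factors
that grow with $n$ can be achieved in polynomial time?
\item \emph{Nonnegative rank.} Our labels are short on average, but not in the
worst case. Does Theorem~\ref{thm:main} hold with the stronger conclusion
$\operatorname{rank}_+(p)\le n^\eps$ for satisfiable formulas?
\item \emph{Membership in NP.} The question of~\cite{BV}, whether the exact
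threshold problems on general tables belong to NP, is not addressed here.
\end{enumerate}

\end{document}
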